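\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lm}{Lemma}

\begin{document}

\begin{center}
{\Large\bf Newhouse laminations of codimension one\\[3pt]
in two-parameter unfoldings of a homoclinic tangency}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip
\noindent{\bf Abstract.}
We prove that the parameter plane of the real quadratic H\'enon family contains $C^\infty$ curves along which infinitely many sinks persist simultaneously. A Cantor set of such curves exists in every real-analytic two-parameter family of surface diffeomorphisms that generically unfolds a quadratic homoclinic tangency of a dissipative saddle, provided the product of the multipliers is not constant along the tangency curve. The Newhouse laminations known so far, due to Benedicks, Martens and Palmisano, have codimension two, and those authors expected that codimension one does not occur.

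\section{Introduction}

A surface diffeomorphism close to one with a homoclinic tangency of a dissipative saddle can have infinitely many attracting periodic orbits, or sinks. Newhouse \cite{N74,N79} showed that this happens on a residual subset of an open set of maps, and Robinson \cite{R83} gave the version for one-parameter families. Each sink survives on an open set of parameters, its stability window. In a parameter plane these windows look like strips which become very thin as the period grows. How large can the intersection of infinitely many of them be?

The measure and the dimension of the set of parameters with infinitely many sinks were studied in \cite{TY,GK,BD}. Our question is a different one: it asks whether the \emph{same} infinite collection of sinks can be continued. Catsigeras, Cerminara and Enrich \cite{CCE} obtained such a continuation along an infinite-dimensional manifold of diffeomorphisms and asked whether its codimension has to be infinite. Benedicks, Martens and Palmisano \cite{BMP} answered this by constructing \emph{Newhouse laminations} inside a given finite-parameter unfolding. Infinitely many sinks persist along each leaf, and the leaves have codimension two. See \cite{MPT} for a holomorphic version and \cite{P} for other types of attractors. In a family with two parameters, such as the H\'enon family, these leaves are points. The introduction of \cite{BMP} ends with the prediction that Newhouse laminations of codimension one should not be expected. In another direction, Berger \cite{B} constructed locally generic families, of surface endomorphisms and of diffeomorphisms in higher dimension, with infinitely many sinks at every parameter. That construction perturbs the family, so it does not apply to a prescribed one.

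In this paper we show that Newhouse laminations of codimension one do exist. They occur in the H\'enon family and, under a mild non-degeneracy condition, in every analytic two-parameter unfolding of a dissipative tangency.

The overall scheme is inductive, as in \cite{BMP}: a tangency is used to produce a sink together with a new tangency. The difficulty is to keep the curve of new tangencies inside the window of the new sink over an interval whose length does not shrink. After rescaling, the return map near a tangency is close to $Y\mapsto M-Y^2$, and the fold of the unstable manifold is the same parabola shifted by a number $\rho$. The fold touches the boundary of the basin of the attracting fixed point, for a suitable $M$, if $1/4<\rho<9/4$. But $\rho$ is a product of large powers of multipliers, so for simple orbits it leaves this range after a tiny change of parameters.

We use orbits of period of order $k^2$ which make of order $k$ rounds near the tangency. Each round adds to $\log\rho$ a convex corner, at a place that we can choose. A long stay near an auxiliary saddle adds a concave function. The integers that describe the orbit can then be selected so that all these terms, of total size $k^2$, cancel up to an error less than $\log 3$ on a fixed interval.

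The tools for studying the return maps are known. Cross coordinates go back to Shilnikov \cite{Sh}, and the rescaling to a quadratic map to \cite{TY,PT}. The role of the ratio $\theta$ of the logarithms of the multipliers was found by Gavrilov and Shilnikov \cite{GaS}. Gonchenko, Li and Turaev \cite{GLT} rescale return maps that pass by two tangencies, using $\theta$ as a control parameter in the regime where the ratio of two consecutive stays near the saddle is close to $\theta$. Each of our rounds is in that regime. The rounding argument in Section~\ref{s:bal} is of the kind used in sigma-delta quantization \cite{DD}.

\section{Problem setting and results}

\subsection{Tangency arcs and persistent sinks}

Let $f_\varepsilon$ be a family of diffeomorphisms of a real-analytic surface, real-analytic jointly in the point and in the parameter $\varepsilon$, which ranges over an open subset of $\mathbb R^2$. By a \emph{saddle} we mean a fixed point $p$ of some iterate $T_p$ of $f_\varepsilon$, with multipliers $|\lambda|<1<|\sigma|$. We call $T_p$ the \emph{local map}, and write $W^s(p)$, $W^u(p)$ for the invariant manifolds of the orbit of $p$. The saddle is \emph{dissipative} if $|\lambda\sigma|<1$. Put
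\[
\chi=\log|\sigma|,\qquad \theta=-\frac{\log|\lambda|}{\log|\sigma|}.
\]

Near a quadratic tangency of $W^u(p)$ and $W^s(p)$, the \emph{splitting parameter} $\mu(\varepsilon)$ is the critical value, on the piece of $W^u(p)$, of a defining function of the piece of $W^s(p)$. A \emph{tangency arc} of $p$ is a compact analytic arc in the parameter plane along which such a tangency persists and unfolds generically, that is, $\mu=0$ and $d\mu\ne0$.

A sink \emph{persists} on a set of parameters if it depends continuously on the parameter in this set and its multipliers stay inside the unit circle.

A \emph{Newhouse lamination of codimension one} is a family of pairwise disjoint curves, called leaves, with the following two properties.
\begin{itemize}
\item In some analytic local coordinates $(u,t)$ the leaves are graphs $u=g_\omega(t)$ over a common non-degenerate compact interval $I$. Here $\omega\in\{0,1\}^{\mathbb N}$, and $\omega\mapsto g_\omega$ is a continuous map into $C^\infty(I)$.
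\item On each leaf there are infinitely many distinct sinks, each of which persists on the whole leaf.
\end{itemize}

\subsection{The main theorem and the H\'enon family}

\begin{theorem}\label{t1}
Let $\gamma$ be a tangency arc of a dissipative saddle, and suppose that $\lambda\sigma$ is not constant on $\gamma$. Then every neighborhood of every point of $\gamma$ contains a Newhouse lamination of codimension one.
\end{theorem}

No non-resonance or thickness condition is imposed, and the family is not perturbed. In particular, the theorem applies to the H\'enon family
\[
H_{a,b}(x,y)=(y,\ a-y^2-bx).
\]

\begin{theorem}\label{t2}
There are a non-degenerate interval $[b_1,b_2]\subset(0,1)$ and a Cantor set of $C^\infty$ functions $a_\omega:[b_1,b_2]\to\mathbb R$, with disjoint graphs, such that for each $\omega$ infinitely many sinks of $H_{a_\omega(b),b}$ persist for all $b\in[b_1,b_2]$.

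Such families of curves exist arbitrarily close to $(a,b)=(2,0)$, for both signs of $b$. They also exist arbitrarily close to any parameter with $0<|b|<1$ at which there is a quadratic homoclinic tangency with $\partial\mu/\partial a\neq0$.
\end{theorem}

These results concern families with two parameters. We do not claim the existence of leaves of codimension one in families with three or more parameters, nor that our leaves are analytic.

\section{Normal forms of the local and global maps}

All analytic objects defined along a compact arc of parameters are extended holomorphically to a small complex neighborhood. Estimates of derivatives then follow from the Cauchy inequalities on slightly smaller domains. The first lemma is the two-dimensional analytic case of a standard normal form, cf.\ \cite{GST}.

\begin{lm}\label{l:loc}
Let a saddle be defined along a compact arc of parameters. Near it there are real-analytic coordinates, holomorphic for $|x|,|y|<2$ and for parameters near the arc, in which the local map is
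\[
\bar x=\lambda x\,(1+O(xy)),\qquad \bar y=\sigma y\,(1+O(xy)).
\]
There is $\zeta<1$ with the following property. For large $n$ and $|x_0|,|y_n|\le1$ there is an orbit segment $(x_j,y_j)_{0\le j\le n}$, holomorphic in $x_0,y_n$ and the parameters and real for real data, such that
\begin{equation}\label{cross}
x_n=\lambda^nx_0\,(1+O(\zeta^n)),\qquad y_0=\sigma^{-n}y_n\,(1+O(\zeta^n)).
\end{equation}
\end{lm}

\begin{proof}
Straighten the local invariant manifolds and linearize the map on each of them. Then $\bar x=\lambda x(1+v_1)$ and $\bar y=\sigma y(1+v_2)$, with $v_1(x,0)=v_2(0,y)=0$. Replace $x$ and $y$ by
\[
x\prod_{j\ge1}\bigl(1+v_1(0,\sigma^{-j}y)\bigr)^{-1},\qquad
y\prod_{j\ge0}\bigl(1+v_2(\lambda^jx,0)\bigr).
\]
The new $v_1,v_2$ vanish on both axes. A dilation gives the stated domain. An orbit segment is a solution of
\[
\lambda^{-j}x_j=x_0\prod_{i<j}(1+v_1(x_i,y_i)),\qquad
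\sigma^{n-j}y_j=y_n\prod_{j\le i<n}(1+v_2(x_i,y_i))^{-1}.
\]
Take the left-hand sides as unknowns, of modulus at most $3/2$. All products $x_iy_i$ are then exponentially small in $n$, so the right-hand sides define a contraction. Its fixed point satisfies \eqref{cross}.
\end{proof}

A \emph{global map} from a saddle $p$ to a saddle $p'$ is an iterate of $f_\varepsilon$ along a connecting orbit. It takes a neighborhood of an exit point $(0,y^-)$ in the chart of $p$ to a neighborhood of an entry point $(x^+,0)$ in the chart of $p'$. We can assume $0<|x^+|,|y^-|<1/2$. The global map is \emph{transverse} if the number $\ell=\partial\bar y/\partial y\,(0,y^-)$ is not zero. In this case $x^+,y^-,\ell$ are analytic functions of the parameters.

Near a tangency arc of $p$, the global map $F$ along the orbit of tangency is a \emph{fold}:
\begin{equation}\label{fold}
\bar x=\Phi(x,y),\qquad \bar y=\nu(x)+D(x,y)\,(y-y_c(x))^2,\qquad \nu(x)=\mu+cx+O(x^2).
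\end{equation}
From now on $x^+$ and $y^-$ refer to $F$. We set
\[
y^-=y_c(0),\qquad x^+=\Phi(0,y^-),\qquad h=\Phi_y(0,y^-),\qquad d=D(0,y^-).
\]
Here $d\ne0$, and the Jacobian of $F$ at the exit point is $-hc\ne0$.

\subsection{Rescaling lemma}

A \emph{chain} is a composition of global maps and powers of local maps that leads from a neighborhood of $(x^+,0)$ to a neighborhood of $(0,y^-)$. The powers of local maps are called \emph{stays}. We write a chain $\mathcal C$ in cross form,
\[
\mathcal C\bigl(\xi,B(\xi,\eta)\bigr)=\bigl(A(\xi,\eta),\eta\bigr),\qquad
(\xi,\eta)\in\Pi=\{|\xi-x^+|<r,\ |\eta-y^-|<r\},
\]
where $r>0$ is small and fixed. Let $A_0,B_0$ and $1/U$ be the values of $A,B$ and $B_\eta$ at the center of $\Pi$, and let $\|\cdot\|$ be the supremum over $\Pi$. Note that $1/B_\eta$ is the lower right entry of $D\mathcal C$, and that $A_\xi/B_\eta=\det D\mathcal C$.

Consider a sequence of chains $\mathcal C_k$ with sets $\Omega_k$ of complex parameters near the tangency arc. We call it \emph{regular} if $A,B$ are holomorphic in $(\xi,\eta)$ and the parameters, are real for real data, and satisfy
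\begin{equation}\label{reg}
A\to0,\qquad B\to0,\qquad U\to\infty,\qquad UB_\eta\to1,\qquad UA_\xi\to0
\end{equation}
uniformly as $k\to\infty$. Then $(\xi,\eta)$ are coordinates on the thin strip where the chain is defined. We express the return map $F\circ\mathcal C_k$ in these coordinates.

The limit of the return maps will be
\begin{equation}\label{lim}
(X,Y)\mapsto(Y,\ M-Y^2).
\end{equation}
For $M>-1/4$ put $\beta=\beta(M)=-\frac12(1+\sqrt{1+4M})$, so that $M-\beta=\beta^2$. The fixed point $(\beta,\beta)$ has multipliers $0$ and $-2\beta>1$. The other fixed point is a sink for $-1/4<M<3/4$. A holomorphic map close to \eqref{lim} has a saddle $p_\beta$ near $(\beta,\beta)$. By the stable manifold theorem, which does not require invertibility, $W^s(p_\beta)$ contains a graph $Y=\beta+o(1)$ over any given bounded disc of values of $X$, namely a preimage of the local stable manifold. This graph is holomorphic in $X$ and in the parameters.

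\begin{lm}\label{l:res}
For a regular sequence of chains and large $k$ there are holomorphic functions $\xi_0=x^++o(1)$, $\eta_0=y^-+o(1)$ and
\begin{equation}\label{M}
M=-dU^2\bigl(\mu+cA_0-B_0+O(\|A\|^2+\|B\|^2)\bigr)
\end{equation}
of the parameters, such that the following holds in the coordinates
\[
X=-dU(\xi-\xi_0)/h,\qquad Y=-dU(\eta-\eta_0).
\]
The terms $o(1)$ are holomorphic and tend to zero uniformly for bounded complex $X,Y,M$.
\begin{enumerate}
\item[(a)] The return map is $\bar X=Y+o(1)$, $\bar Y=M-Y^2+o(1)$. If $U^2A_\xi\to0$, this holds for all $|\xi-x^+|<r/2$, and not only for bounded $X$.
\item[(b)] If $U^2A$ is bounded, then $F(W^u_{\rm loc}(p))$ contains the curve
\[
Y\mapsto\bigl(Y+o(1),\ M-\rho-Y^2+o(1)\bigr),\qquad\text{where}\quad \rho=-cd\,U^2A_0 .
\]
\item[(c)] Suppose that $\sigma<0$ and that there is a transverse global map from $p$ to $p$. For real parameters with $M$ in a given compact subset of $(-1/4,\infty)$, the manifold $W^u(p_\beta)$ meets $W^s(p)$ transversely, at a point that depends continuously on the parameters.
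\end{enumerate}
\end{lm}

The proof is in Section~\ref{s:res}. We will use $M$ as a parameter in the following situation. Let $(\mu,t)$ be coordinates near the tangency arc, let $\Omega_k$ be the product of the disc $|\mu|<R_k$ and a domain of values of $t$, and suppose that $\|A\|+\|B\|+|U|^{-2}=o(R_k)$ uniformly. By Rouch\'e's theorem, for bounded $M$ equation \eqref{M} has a unique solution $\mu=\mu_k(M,t)$. It is holomorphic, and
\begin{equation}\label{mu}
\mu_k=B_0-cA_0+O(\|A\|^2+\|B\|^2+|U|^{-2}).
\end{equation}

\subsection{Multi-round return maps}

In this subsection we fix a tangency arc of $p$ and assume the following along it.

\medskip
\noindent{\bf(C1)} We have $\lambda<0$, $\sigma<0$, $\chi<3/4$ and $\theta>2$. There is a transverse global map $T$ from $p$ to $p$. The function $\theta$ is a coordinate on the arc; it ranges over an interval $I$.

\medskip
Thus $(\mu,\theta)$ are coordinates near the arc. Denote the exit and entry points of $T$ by $(0,y_1)$ and $(x_1,0)$. For the long chains we need a second assumption.

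\medskip
\noindent{\bf(C2)} There is a dissipative saddle $q$, with unstable multiplier $\sigma_q$, and there are transverse global maps $T_{pq}$ from $p$ to $q$ and $T_{qp}$ from $q$ to $p$.

\medskip
Let $(0,y_2)$ be the exit point of $T_{pq}$. Consider
\[
G=\frac{\log|\sigma_q|}{\chi}
\]
as a function of $\theta$ along the arc. The long chains are
\begin{equation}\label{chain}
\mathcal C_k=T_p^K\;\mathcal W_J\cdots\mathcal W_1\;T\,T_p^k\,T_{qp}\,T_q^N\,T_{pq}\,T_p^n,
\qquad \mathcal W_i=T\,T_p^{m_i}\,F\,T_p^k .
\end{equation}
The integers depend on $k$. For some constant $C$ they satisfy
\begin{equation}\label{size}
k^2/C\le n,N,K\le Ck^2,\qquad J\le Ck,\qquad k\le m_i\le Ck .
\end{equation}
We also require
\begin{equation}\label{par}
cdx_1\lambda^k<0,\qquad cdx_1\lambda^K<0,\qquad dy_1\sigma^{-m_i}>0 .
\end{equation}
Since $\lambda$ and $\sigma$ are negative, \eqref{par} only prescribes the parities of $k$, $K$ and the $m_i$. Put
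\[
L_\chi(z)=\chi^{-1}\log(1+e^{\chi z}).
\]

\begin{lm}\label{l:ch}
\begin{enumerate}
\item[(a)] Under {\rm(C1)}, the chains $T_p^kTT_p^m$ with $k\le m\le Ck$ are regular on a fixed complex neighborhood of the arc. Up to factors $1+o(1)$ they have $A=x_1\lambda^k$, $B=y_1\sigma^{-m}$ and $U=\ell_T\sigma^{k+m}$. Moreover, $U^2A_\xi\to0$.
\item[(b)] Under {\rm(C1)}, {\rm(C2)}, \eqref{size} and \eqref{par}, the chains \eqref{chain} are regular on
\[
\Omega_k=\{|\mu|<\exp(-k^{3/2}),\ \operatorname{dist}(\theta,I)<k^{-3}\},
\]
and
\[
A=x_1\lambda^K(1+o(1)),\qquad B=y_2\sigma^{-n}(1+o(1)),\qquad |U|\ge|\sigma|^n .
\]
The function $\rho=-cdU^2A_0$ satisfies $\rho(\mu,\theta)=\rho(0,\theta')(1+o(1))$, where $\theta'$ is the point of $I$ nearest to $\theta$. On the arc, $\rho>0$ and $\log\rho=\chi S+o(1)$, where
\begin{equation}\label{S}
S=2(n+k)+K(2-\theta)+2NG+E_0+JE+\sum_{i=1}^J\bigl[2k+m_i+L_\chi(m_i-k\theta-\tau)\bigr].
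\end{equation}
Here $E_0,E,\tau$ are analytic functions of $\theta$ near $I$ that do not depend on the integers.
\end{enumerate}
\end{lm}

The proof is in Section~\ref{s:ch}. We will have no control of $E_0,E,\tau$, because they change with the tangency at each step of the induction. The point of the next lemma is that its hypothesis involves only $G$.

\medskip
\noindent{\bf(C3)} For some positive constants $\alpha,\kappa,\delta$, the following inequalities hold on $I$:
\[
1.1<-2\alpha G''<1.3,\qquad \frac\delta2<2\alpha G'-\kappa<\frac{3\delta}2,\qquad
\kappa(\theta-2)-2\alpha G>2\delta(\theta+2).
\]

\begin{lm}\label{l:bal}
Assume {\rm(C1)--(C3)}. For every large $k$ of the parity required by \eqref{par} there are integers $n,N,K,J,m_1,\dots,m_J$ satisfying \eqref{size} and \eqref{par}, with $C$ independent of $k$, such that
\[
\bigl|\chi S-\log(3/4)\bigr|\le1\qquad\text{on the whole of } I .
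\]
\end{lm}

The proof is in Section~\ref{s:bal}.

\section{Proofs of Theorems \ref{t1} and \ref{t2}}

We first find one tangency arc that satisfies (C1)--(C3). After that the interval $I$ is never shortened.

\subsection{A tangency arc satisfying (C1)}\label{s:c1}

The following fact is standard, cf.\ \cite[Ch.~6]{PT}.

\begin{lm}\label{l:cheb}
Consider a sequence of real-analytic families of local diffeomorphisms with parameters $M$ and $t$, where $t$ ranges over a compact interval. Suppose that it converges to \eqref{lim}, uniformly in $t$ and on bounded sets of complex $X,Y,M$. There are values $M_*$ arbitrarily close to $2$ with the following property. For all late members of the sequence, the fixed point near $(1,1)$ has a tangency arc $M=M(t)$ with $\partial\mu/\partial M\neq0$, and it has a transverse homoclinic orbit along this arc. Uniformly on the arc, $M(t)\to M_*$ and the unstable multiplier tends to $\sigma_*=1-\sqrt{1+4M_*}$, which is close to $-2$.
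\end{lm}

\begin{proof}
Let $Q_M(Y)=M-Y^2$, and first take $M=2$. The iterates of $0$ and of $-1$ under the inverse branch $\sqrt{2-Y}$ converge to the fixed point $1$ and avoid the critical point. As $Q_2(-1)=1$, the point $-1$ lies on a non-critical homoclinic orbit. All this persists for $M$ near $2$.

Let $Y_j(M)$ be the $j$-th image of the continuation of $-1$ under the branch $-\sqrt{M-Y}$. Then $Y_j\to\beta$ uniformly on a complex neighborhood of $M=2$. The function $Q_M^2(0)-\beta(M)$ vanishes at $M=2$ and has derivative $-8/3$ there. Hence, for large $j$, the function $Q_M^2(0)-Y_j(M)$ has a simple real zero $M_*$ close to $2$.

For the map \eqref{lim}, the unstable manifold of our fixed point therefore contains graphs over the $Y$-axis near $Y=0$ and near $Y=Y_0$. The stable set contains the horizontal lines $Y=Y_0$ and $Y=Y_j$. These curves are obtained from the local invariant manifolds along non-critical orbits. So their compact pieces persist, with derivatives in the variables and in $M$, under small perturbations. The crossing at $Y=Y_0$ is transverse. On the second image of the graph near $Y=0$, the height above the line $Y=Y_j$ is $Q_M^2(Y)-Y_j(M)$. This function of $Y$ has a non-degenerate critical point at $0$, and the critical value has a simple zero at $M_*$. The implicit function theorem gives the tangency arc.
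\end{proof}

Let $\gamma$ be as in Theorem~\ref{t1}. By analyticity, $\lambda\sigma$ is not constant on any subarc, so we may assume that $\gamma$ lies in the prescribed neighborhood. Take coordinates $(\mu,t)$ near $\gamma$. By Lemma~\ref{l:loc} and dissipativity, the chains $T_p^k$ are regular. We can use $(M,t)$ as parameters, taking $R_k=1/k$, and $\mu_k$ is exponentially small by \eqref{mu}.

Lemmas \ref{l:res}(a) and \ref{l:cheb} give a new saddle, with a transverse homoclinic orbit and with a tangency arc close to $\gamma$ that is a graph over $t$. On this arc its multipliers satisfy
\[
\tilde\sigma=\sigma_*+o(1),\qquad \tilde\lambda\tilde\sigma=-hc\,(\lambda\sigma)^k(1+o(1)).
\]
Hence $k^{-1}\log|\tilde\lambda\tilde\sigma|$ and $k^{-1}\tilde\theta$ converge uniformly to non-zero multiples of the non-constant function $\log|\lambda\sigma|$ on $\gamma$. So for large $k$ neither $\tilde\lambda\tilde\sigma$ nor $\tilde\theta$ is constant on the new arc. Also $\tilde\theta>2$ and $-2.1<\tilde\sigma<-1$; note that $\log2.1<3/4$.

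If $\tilde\lambda>0$, then $\tilde\lambda\tilde\sigma<0$. In this case we repeat the construction, starting from the new arc, and choose the parity of $k$ so that the next product of multipliers is positive. In either case we obtain a saddle with two negative multipliers. We rename it $p$ and pass to a subarc on which the derivative of $\theta$ does not vanish. Then (C1) holds.

\subsection{The auxiliary saddle}\label{s:q}

We stay on this arc, so $\mu=0$. Fix an interior value $\theta_0$. Consider the chains $T_p^kTT_p^m$ with $m=k\theta_0+O(1)$ and with parities such that
\[
dy_1\sigma^{-m}>0,\qquad cdx_1\lambda^k>0 .
\]
The second sign is opposite to the one in \eqref{par}. Put $z=k(\theta-\theta_0)$. For bounded complex $z$, formula \eqref{M} and Lemma~\ref{l:ch}(a) give
\[
M=\Lambda_k(\theta)\Bigl(1-\frac{cx_1\lambda^k}{y_1\sigma^{-m}}+o(1)\Bigr),\qquad
\Lambda_k=dy_1\ell_T^2\,\sigma^{2k+m}.
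\]
We have $\Lambda_k(\theta_0)\to+\infty$, and $|\lambda^k\sigma^m|=e^{\chi(m-k\theta)}$ for real $\theta$. Along a subsequence, therefore,
\[
M/\Lambda_k(\theta_0)\longrightarrow e^{c_1z}\bigl(1-c_2e^{-\chi(\theta_0)z}\bigr)
\]
locally uniformly in $z\in\mathbb C$, with $c_1\in\mathbb R$ and $c_2>0$. The limit has a real zero at which its derivative is positive. Inverting near this zero, we get
\[
\theta=\theta_k+\epsilon_k\,(M+o(1)),\qquad \theta_k\to\theta_0,\quad \epsilon_k>0,\quad \epsilon_k\to0,
\]
holomorphically on bounded sets of $M$.

Let $q=p_\beta$ for $M$ near $1$. This saddle is dissipative, since its stable multiplier tends to zero. As a function of $M$, the ratio $G$ converges with its derivatives to
\[
\chi(\theta_0)^{-1}\log\bigl(1+\sqrt{1+4M}\bigr).
\]
This function has positive first derivative and negative second derivative. Since $\epsilon_k\to0$, for large $k$ the derivatives with respect to $\theta$ satisfy
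\begin{equation}\label{conc}
G''<0,\qquad (\theta-2)G'>G
\end{equation}
at the point where $M=1$.

Lemma~\ref{l:res}(c) provides $T_{qp}$. To find $T_{pq}$, recall that $U^2A_\xi\to0$. By Lemma~\ref{l:res}(a), the preimage of $W^s_{\rm loc}(q)$ contains a curve $Y=\beta+o(1)$ over the whole disc $|\xi-x^+|<r/2$. In the chart of $p$ this is a holomorphic graph $y=y_1\sigma^{-m}(1+o(1))$. Its intersections with $F(W^u_{\rm loc}(p))$ are given by
\[
D(0,\eta)(\eta-y^-)^2=y_1\sigma^{-m}(1+o(1)).
\]
Rescale $\eta-y^-$ by the real number $(y_1\sigma^{-m}/d)^{1/2}$. The limit equation has the simple roots $\pm1$, so there are two real transverse intersections. This proves (C2). We fix such a $k$, and with it the saddle $q$.

At the point where \eqref{conc} holds, define $\alpha$ by $-2\alpha G''=1.2$ and put $\kappa=2\alpha G'-\delta$. For small $\delta>0$ we have $\kappa>0$, and all the inequalities in (C3) hold at this point. So they hold on a short compact interval $I$ around it. Let $\gamma_0$ be the part of the arc over $I$.

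\subsection{The inductive step}

Let $u$ be the splitting parameter of $\gamma_0$, and fix the coordinates $(u,\theta)$. Fix a neighborhood $V$ of $\gamma_0$, inside the prescribed one, in which $p,q,T,T_{pq},T_{qp}$ persist and the inequalities on the multipliers in (C1) and (C2) hold.

Call an arc \emph{admissible} if it is an analytic graph $u=g(\theta)$ over the whole of $I$, lies in $V$, is a tangency arc of $p$ for some homoclinic orbit, and satisfies (C3) with the constants just chosen. Condition (C3) concerns only the function $G(g(\theta),\theta)$, so it is open with respect to $g\in C^2(I)$. The arc $\gamma_0$ is admissible.

\begin{lm}\label{l:step}
Every admissible arc $\gamma$ is the $C^\infty$ limit of admissible arcs $\gamma_k$ disjoint from $\gamma$, such that a sink persists on the whole of $\gamma_k$. The distance from $p$ to the orbit of this sink tends to zero uniformly as $k\to\infty$.
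\end{lm}

\begin{proof}
Let $F$ and $\mu$ be the fold and the splitting parameter of $\gamma$. Take the chains \eqref{chain} with the integers of Lemma~\ref{l:bal}. Since $3/(4e)>0.27$ and $3e/4<2.1$, Lemma~\ref{l:ch}(b) gives, for large $k$,
\begin{equation}\label{rho}
0.27\le\rho(0,\theta)\le2.1\qquad(\theta\in I).
\end{equation}
Thus $U^2A$ is bounded on $\Omega_k$, and both $A$ and $U^{-2}$ are $O(|\sigma|^{-2n})$. As $n\ge k^2/C$, we can use $(M,\theta)$ as parameters. By \eqref{mu},
\begin{equation}\label{small}
\mu_k(M,\theta)=y_2\sigma^{-n}(1+o(1))
\end{equation}
for bounded $M$ and $\operatorname{dist}(\theta,I)<k^{-3}$.

Compare the parabola of Lemma~\ref{l:res}(b) with the piece $Y=\beta+o(1)$ of $W^s(p_\beta)$. The difference of their heights has a non-degenerate critical point near $X=0$. The critical value is a holomorphic function of $(M,\theta)$, equal to
\[
M-\beta(M)-\rho(0,\theta')+o(1).
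\]
The function $M-\beta(M)=\beta(M)^2$ has positive derivative and maps $(-1/4,3/4)$ onto $(1/4,9/4)$. By \eqref{rho} and Rouch\'e's theorem, the critical value has a unique zero $M_k(\theta)$ in a small complex neighborhood of a fixed compact subinterval of $(-1/4,3/4)$. This zero is simple, is holomorphic for $\operatorname{dist}(\theta,I)<k^{-3}$, and is real for real $\theta$.

Let $\gamma_k'$ be the arc $\mu=\mu_k(M_k(\theta),\theta)$, $\theta\in I$. By \eqref{small} it is disjoint from $\gamma$. By the Cauchy inequalities, the $j$-th derivative of the function defining it is $O(k^{3j}e^{-k^2/C'})$ for some $C'>0$. Hence $\gamma_k'\to\gamma$ in $C^\infty$.

Along $\gamma_k'$ the value of $M$ stays in a compact subinterval of $(-1/4,3/4)$ that does not depend on $k$. So the attracting fixed point of \eqref{lim} gives a sink that persists on a neighborhood of $\gamma_k'$. Its orbit includes the stay $T_p^n$, and therefore passes within $o(1)$ of $p$.

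Now fix $k$. Along $\gamma_k'$, the manifolds $W^u(p)$ and $W^s(p_\beta)$ have a quadratic tangency that unfolds generically. By Lemma~\ref{l:res}(c), there is a transverse global map from $p_\beta$ to $p$ along the whole arc. Pull $W^s_{\rm loc}(p)$ back by this map and then by high powers of the local map of $p_\beta$. By Lemma~\ref{l:loc}, the resulting pieces of $W^s(p)$ converge to $W^s_{\rm loc}(p_\beta)$, uniformly on a fixed complex neighborhood in the variables and the parameters. By the implicit function theorem they give tangency arcs of $p$, graphs over the whole of $I$, which converge to $\gamma_k'$ in $C^\infty$. Take for $\gamma_k$ one of them that is sufficiently close to $\gamma_k'$. For large $k$ it is admissible, because (C3) is open.
\end{proof}

\subsection{Proof of Theorem \ref{t1}}

Fix a small $\epsilon>0$. To each finite binary word $w$ we assign an admissible arc $u=g_w(\theta)$ and a strip
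\[
V_w=\{|u-g_w(\theta)|\le\epsilon_w,\ \theta\in I\}\subset V,\qquad \epsilon_w>0,
\]
on which $|w|$ distinct sinks persist. The empty word is assigned $\gamma_0$.

Suppose that $g_w$ and $V_w$ are given. On the compact set $V_w$, the orbits of the sinks already constructed stay at a positive distance from $p$. By Lemma~\ref{l:step}, there is an admissible arc $u=g_{w0}(\theta)$ with $0<|g_{w0}-g_w|<\epsilon_w$ that carries a further sink, distinct from these. A much later member of the same sequence gives a second such arc $u=g_{w1}(\theta)$, disjoint from the first. We can require
\[
\|g_{wi}-g_w\|_{C^{|w|+1}(I)}<2^{-|w|}\epsilon,\qquad i=0,1 .
\]
Choose disjoint strips $V_{w0},V_{w1}\subset V_w$ around the two arcs, so thin that the new sinks persist on them and remain distinct from the old ones.

For $\omega\in\{0,1\}^{\mathbb N}$, the functions $g_w$ corresponding to the initial words $w$ of $\omega$ converge in $C^\infty(I)$ to a function $g_\omega$. The convergence is uniform in $\omega$, so $g_\omega$ depends continuously on $\omega$. The graph of $g_\omega$ lies in all the corresponding strips. Hence different graphs are disjoint, and infinitely many sinks persist on each of them. \qed

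\subsection{Proof of Theorem \ref{t2}}

A quadratic tangency with $\partial\mu/\partial a\ne0$ continues to a tangency arc that is a graph over $b$. For a saddle of period $j$ we have $\lambda\sigma=b^j$. If $0<|b|<1$, the hypotheses of Theorem~\ref{t1} are therefore satisfied. Taking $t=b$ in Section~\ref{s:c1}, we obtain an arc $\gamma_0$ that is a graph over $b$. The leaves are as $C^1$-close to $\gamma_0$ as we wish, so they contain graphs over a common interval of values of $b$.

Finally, $H_{a,b}$ tends to \eqref{lim}, with $M=a$, as $b\to0$. Apply Lemma~\ref{l:cheb} with $b=\pm t/j$, where $t\in[1,2]$ and $j\to\infty$. It gives tangencies of the required kind arbitrarily close to $(2,0)$, for both signs of $b$. \qed

\section{Proofs of Lemmas \ref{l:res}, \ref{l:ch} and \ref{l:bal}}

\subsection{Proof of Lemma \ref{l:res}}\label{s:res}

\noindent{\bf Step 1.}
Restrict $\eta$ to a smaller fixed disc around $y^-$, so that $|\Phi(A,\eta)-x^+|<r/2$. By \eqref{fold}, the return map $(\xi,\eta)\mapsto(\bar\xi,\bar\eta)$ is given by $\bar\xi=\Phi(A,\eta)$ and $\Psi=0$, where $A=A(\xi,\eta)$ and
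\[
\Psi(\xi,\eta,\bar\eta)=\nu(A)+D(A,\eta)(\eta-y_c(A))^2-B\bigl(\Phi(A,\eta),\bar\eta\bigr).
\]
By \eqref{reg},
\begin{equation}\label{psi}
\Psi_\xi=O(\|A_\xi\|)=o(1/U),\qquad \Psi_{\bar\eta}=-1/U+o(1/U).
\end{equation}
Define $(\xi_0,\eta_0)$ by the equations $\Phi(A,\eta)=\xi$ and $\Psi_\eta(\xi,\eta,\eta)=0$. For $A=B=0$ they have the non-degenerate solution $(x^+,y^-)$. So they have a holomorphic solution within $O(\|A\|+\|B\|)$ of it. Put $M=-dU^2\Psi(\xi_0,\eta_0,\eta_0)$. Then \eqref{M} holds.

\medskip
\noindent{\bf Step 2.}
By the choice of $\eta_0$,
\[
\Psi(\xi_0,\eta,\eta_0)=\Psi(\xi_0,\eta_0,\eta_0)+(d+o(1))(\eta-\eta_0)^2+O(|\eta-\eta_0|^3).
\]
Together with \eqref{psi}, this gives, for bounded $Y$ and $\bar Y$,
\[
-dU^2\Psi=M-Y^2-\bar Y+o(1)+O\bigl(|U|^2\|A_\xi\|\,|\xi-\xi_0|\bigr).
\]
The last term is $o(1)$ if $X$ is bounded, and also if $U^2A_\xi\to0$. We solve for $\bar Y$ by Rouch\'e's theorem. Furthermore,
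\[
\bar\xi-\xi_0=(h+o(1))(\eta-\eta_0)+O(\|A_\xi\|),
\]
so $\bar X=Y+o(1)$. This proves (a).

The coordinates of the point $F(0,\eta)$ satisfy the same equations with $A$ replaced by $0$. Suppose that $U^2A$ and $Y$ are bounded, and take $\xi=\xi_0$. The replacement changes $\bar X$ by $O(U\|A\|)=o(1)$. It changes $\Psi$ by $-cA_0+o(\|A\|)$, and hence changes $-dU^2\Psi$ by $-\rho+o(1)$. This proves (b).

\medskip
\noindent{\bf Step 3.}
To prove (c), fix a small $r_1>0$ and consider real points with
\[
|\eta-\eta_0|\le r_1,\qquad |\bar\eta-\eta_0|\le r_1,\qquad |\xi-\xi_0|\le3|h|r_1 .
\]
The Cauchy inequalities applied to \eqref{psi} show that $\Psi_{\xi\eta}$ and $\Psi_{\bar\eta\eta}$ are $o(1/U)$. Thus, for large $k$,
\[
\Psi_\eta=2d(\eta-\eta_0)(1+O(r_1))+o(1/U).
\]
Implicit differentiation now gives, in this whole region,
\[
\frac{\partial\bar Y}{\partial Y}=-2Y(1+O(r_1))+o(1),\qquad
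\frac{\partial\bar X}{\partial Y}=1+O(r_1),\qquad
\frac{\partial\bar Y}{\partial X},\ \frac{\partial\bar X}{\partial X}=o(1).
\]
The number $-2\beta$ exceeds $1$ by a definite amount. Let $r_1$ be small compared with this amount. Consider a graph over the $Y$-axis with $|dX/dY|\le2$ that starts at $p_\beta$ and goes in the direction of decreasing $Y$. Its image is a graph of the same kind, over an interval longer by a definite factor, until the image reaches $|\eta-\eta_0|=r_1$. One branch of the local unstable manifold is such a graph. So $W^u(p_\beta)$ contains a graph over $\eta$, with $|d\xi/d\eta|\le2|h|$, that runs from $p_\beta$ to $|\eta-\eta_0|=r_1$.

Next pull $W^s_{\rm loc}(p)$ back by the transverse global map, whose exit point we denote by $(0,y_1)$, and then by $T_p^j$. By Lemma~\ref{l:loc} we get a holomorphic graph $y=w(x)$ in $W^s(p)$, with $w/(y_1\sigma^{-j})\to1$ as $j\to\infty$. Fix a large $j$ with $dy_1\sigma^{-j}>0$. The equation
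\[
D(0,\eta)(\eta-y^-)^2=w(\Phi(0,\eta))
\]
then has a simple real root on each side of $y^-$, within $r_1/2$ of it. As $k\to\infty$ we have $A\to0$, and $\mu\to0$ because $M$ is bounded. So the preimage of $y=w(x)$ under $F\circ\mathcal C_k$ contains two curves that are $C^1$-close to the lines on which $\eta$ equals these roots. One of them crosses the graph in $W^u(p_\beta)$ exactly once, transversely. The crossing depends continuously on the parameters. \qed

\subsection{Proof of Lemma \ref{l:ch}}\label{s:ch}

We prove (b) and comment on (a) at the end. Here ``exponentially small'' means $O(e^{-c_0k})$ for some $c_0>0$, uniformly along the chain. The chain contains $O(k)$ global maps, taken from a fixed finite list, and every stay has length at least $k$.

\medskip
\noindent{\bf Step 1: the cross form.}
For each global map in the chain introduce two unknowns: the $y$-coordinate just before it and the $x$-coordinate just after it. Let them range over the discs of radius $r$ around the coordinates of its exit and entry points. Given these unknowns and $(\xi,\eta)\in\Pi$, formula \eqref{cross} for the adjacent stays determines the other two coordinates, namely $x$ just before the global map and $\bar y$ just after it. Both are exponentially small.

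We now solve the equations of the global map for new values of its two unknowns. For a transverse map we use the implicit function theorem. For the fold in $\mathcal W_i$ we must solve
\begin{equation}\label{root}
(y-y_c(x))\sqrt{D(x,y)/d}=\sqrt{(\bar y-\nu(x))/d}.
\end{equation}
The global maps before and after this fold are both $T$. Hence
\[
\frac{\bar y-\nu(x)}d=\frac{y_1\sigma^{-m_i}}d\,(1+O(r))-\frac{cx_1\lambda^k}d\,(1+O(r))-\frac\mu d .
\]
By \eqref{par}, the numbers $y_1\sigma^{-m_i}/d$ and $-cx_1\lambda^k/d$ are positive on the arc, and their arguments are $o(1)$ on $\Omega_k$. Since $m_i\le Ck$, the product $\mu\sigma^{m_i}$ is exponentially small. So for small $r$ there is no cancellation, and the principal square root in \eqref{root} is holomorphic. The left-hand side of \eqref{root} is a local coordinate in $y$, so we can solve for $y$.

We have obtained a holomorphic map of the polydisc of unknowns into a concentric polydisc of exponentially small radius. Each component depends on at most four unknowns. By the Cauchy inequalities, the map is a contraction of the polydisc of radius $r/2$ in the maximum norm. Its fixed point is holomorphic in $(\xi,\eta)$ and the parameters, and is real for real data. This defines $A$ and $B$.

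At the fixed point all unknowns are exponentially close to the centers of their discs. This gives the stated formulas for $A$ and $B$. It also shows that at the fold in $\mathcal W_i$
\begin{equation}\label{dist}
(y-y_c(x))^2=\frac{y_1\sigma^{-m_i}-cx_1\lambda^k}{d}\,(1+O(e^{-c_0k})).
\end{equation}
In particular, $|y-y_c(x)|\ge{\rm const}\cdot\max(|\sigma|^{-m_i/2},|\lambda|^{k/2})$.

\medskip
\noindent{\bf Step 2: the derivative.}
Follow the vector $(0,1)$ along the chain, and call $|v_x/v_y|$ the slope of a vector $(v_x,v_y)$. There are three cases.
\begin{itemize}
\item Consider a stay of length $j$ near $p$. Differentiation of \eqref{cross} gives
\[
\begin{aligned}
dx_j&=\lambda^j\bigl[(1+O(\zeta^j))\,dx_0+O(\zeta^j)\,dy_j\bigr],\\
dy_0&=\sigma^{-j}\bigl[O(\zeta^j)\,dx_0+(1+O(\zeta^j))\,dy_j\bigr].
\end{aligned}
\]
If the incoming slope is $O(|\sigma|^{j/2})$, then $v_y$ is multiplied by $\sigma^j(1+O(\zeta^j))$ and the outgoing slope is at most $|\lambda|^j$. The same holds near $q$, with its own multipliers.
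\item A transverse global map receives a vector of exponentially small slope. It multiplies $v_y$ by its coefficient $\ell$, up to an exponentially small relative error. The outgoing slope is bounded.
\item The fold in $\mathcal W_i$ receives a vector of slope at most $|\lambda|^k$. This is exponentially small compared with $|y-y_c(x)|$. So $v_y$ is multiplied by $2d(y-y_c(x))$, up to an exponentially small relative error. The outgoing slope is $O(|\sigma|^{m_i/2})$, as the next stay requires.
\end{itemize}
There are only $O(k)$ relative errors, so their product is $1+o(1)$. Consequently $UB_\eta\to1$ on $\Pi$, and by \eqref{dist}
\begin{equation}\label{U}
U^2=(1+o(1))\,(\ell_{pq}\ell_{qp}\ell_T)^2\,\sigma^{2(n+k+K)}\sigma_q^{2N}
\prod_{i=1}^J4d\,\ell_T^2\,\sigma^{2(k+m_i)}\bigl(y_1\sigma^{-m_i}-cx_1\lambda^k\bigr).
\end{equation}
Each factor in the product has modulus greater than $1$ for large $k$. Hence $|U|\ge|\sigma|^n$. The Jacobian of each stay is exponentially small, since $p$ and $q$ are dissipative, and the Jacobian of each global map is bounded. Thus $A_\xi/B_\eta\to0$, and the sequence is regular.

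\medskip
\noindent{\bf Step 3: the formula for $\rho$.}
Every point of $\Omega_k$ is within $O(k^{-3})$ of $(0,\theta')$. The sum of all exponents in \eqref{U} and in $\lambda^K$ is $O(k^2)$, and there is no cancellation in the brackets. So $\rho(\mu,\theta)=\rho(0,\theta')(1+o(1))$.

On the arc, $\rho>0$ by \eqref{par}, and
\[
d\bigl(y_1\sigma^{-m_i}-cx_1\lambda^k\bigr)=|dy_1|\,e^{-\chi m_i}\bigl(1+e^{\chi(m_i-k\theta-\tau)}\bigr),
\qquad \tau=\chi^{-1}\log\Bigl|\frac{y_1}{cx_1}\Bigr| .
\]
Taking logarithms gives \eqref{S}, with
\[
E=\chi^{-1}\log\bigl(4\ell_T^2|dy_1|\bigr),\qquad
E_0=\chi^{-1}\log\bigl(|cdx_1|(\ell_{pq}\ell_{qp}\ell_T)^2\bigr).
\]

The chain in (a) has one transverse global map and no folds. Steps 1 and 2 then apply on a fixed neighborhood of the arc and give the stated formulas. Finally,
\[
U^2A_\xi=O(U\det D\mathcal C)=O(|\lambda\sigma^2|^{k+m})\to0,
\]
because $\theta>2$. \qed

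\subsection{Proof of Lemma \ref{l:bal}}\label{s:bal}

\noindent{\bf Step 1: the function to be approximated.}
Choose a compact interval $I^+=[\theta_-,\theta_+]\subset(2,\infty)$ that contains $I$ in its interior, on which all the functions are defined and (C3) still holds. Put
\[
N=\lfloor\alpha k^2\rfloor,\qquad J=2\lfloor\delta k\rfloor,\qquad K=\kappa k^2+O(1),
\]
with $K$ of the required parity.

The function $\phi_\chi=L_\chi''$ is an even probability density, with $\phi_\chi(z)\le\chi e^{-\chi|z|}$. Moreover, $L_\chi$ is the convolution of $z_+=\max(z,0)$ with $\phi_\chi$. Let $v=\int z^2\phi_\chi(z)\,dz$, which is a smooth function of $\theta$, and let $g=-2\alpha G''\in(1.1,1.3)$.

For large $k$ we can use $s=k\theta+\tau(\theta)$ as a coordinate on $I^+$. Define
\begin{equation}\label{Gamma}
\Gamma(s)=K\theta-2NG-JE-E_0+\chi^{-1}\log\tfrac34-g\,\bigl(\tfrac14+\tfrac v2\bigr).
\end{equation}
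As a function of $\theta$, the right-hand side is $k^2(\kappa\theta-2\alpha G)+O(k)$ in the $C^3$ norm. Its derivatives with respect to $s$ are therefore
\begin{equation}\label{der}
\Gamma'=-k(2\alpha G'-\kappa)+O(1),\qquad \Gamma''=g+O(1/k),\qquad \Gamma'''=O(1/k).
\end{equation}

\medskip
\noindent{\bf Step 2: the choice of the $m_i$.}
Let $s_0<s_1<\dots<s_l$ be the integers in $s(I^+)$ that have the parity required of the $m_i$. Consecutive nodes differ by $2$. Let $P_0$ be the piecewise linear interpolant of $\Gamma$ at these nodes. Let $P_1$ be the piecewise linear function whose value at each $s_j$ is an even integer nearest to $\Gamma(s_j)$. Then $|P_1-P_0|\le1$, and all slopes of $P_1$ are integers.

These slopes equal $\Gamma'+O(1)$. By \eqref{der} and the second condition in (C3), they lie in $(-J,0)$. The jump of the slope at an interior node is half the second difference of the values. It is therefore at least $2\min\Gamma''-2$, which is positive.

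Form the list of the $m_i$ as follows:
\begin{itemize}
\item each interior node is repeated as many times as the jump of the slope there;
\item the multiplicity of $s_l$ is minus the last slope;
\item the multiplicity of $s_0$ is $J$ plus the first slope.
\end{itemize}
The multiplicities are positive integers, and their sum is $J$. Clearly $k\le m_i\le Ck$. Comparing slopes, we find that on $[s_0,s_l]$
\begin{equation}\label{P}
P_1(s)=Z+\sum_{i=1}^J(m_i-s)_+,\qquad Z=P_1(s_l)\in2\mathbb Z .
\end{equation}
We extend $P_1$ to the real line by this formula.

\medskip
\noindent{\bf Step 3: the choice of $n$.}
Define $n$ by
\begin{equation}\label{n}
2n=Z-2k-2K-2kJ-\sum_{i=1}^Jm_i .
\end{equation}
The right-hand side is even, because $J$ is even and all the $m_i$ have the same parity. We have $Z=k^2(\kappa\theta_+-2\alpha G(\theta_+))+O(k)$ and $m_i\le k\theta_++O(1)$. Hence
\[
2n\ge k^2\bigl[\kappa(\theta_+-2)-2\alpha G(\theta_+)-2\delta(\theta_++2)\bigr]-O(k).
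\]
The bracket is positive by the third condition in (C3). Also $n=O(k^2)$. So \eqref{size} holds.

\medskip
\noindent{\bf Step 4: the error.}
Fix $\theta\in I$, and with it the values of $s,\chi,g,v$. Formulas \eqref{S}, \eqref{Gamma}, \eqref{P} and \eqref{n} give the exact identity
\begin{equation}\label{id}
S-\chi^{-1}\log\tfrac34=\int P_1(s+z)\,\phi_\chi(z)\,dz-\Gamma(s)-\frac{gv}2-\frac g4 .
\end{equation}
For large $k$ and $|z|\le k^{1/4}$, the point $s+z$ lies in $[s_0,s_l]$. By \eqref{der},
\[
\Gamma(s+z)=\Gamma(s)+\Gamma'(s)z+\tfrac12gz^2+o(1).
\]
The error of linear interpolation with step $2$ satisfies $0\le(P_0-\Gamma)(s+z)\le g/2+o(1)$. Adding the rounding error, we obtain
\[
\Bigl|P_1(s+z)-\Gamma(s)-\Gamma'(s)z-\tfrac12gz^2-\frac g4\Bigr|\le1+\frac g4+o(1).
\]
For $|z|>k^{1/4}$ the left-hand side is $O(k^2+z^2)$, so these values of $z$ contribute $o(1)$ to its integral against $\phi_\chi$. The density $\phi_\chi$ has mean $0$ and variance $v$. Hence the modulus of \eqref{id} is at most $1+g/4+o(1)$, uniformly on $I$. Since $\chi<3/4$ and $g<1.3$,
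\[
\bigl|\chi S-\log\tfrac34\bigr|\le\tfrac34\cdot1.325+o(1)<1
\]
for large $k$. \qed

\begin{thebibliography}{99}

\bibitem{N74} S.~Newhouse, Diffeomorphisms with infinitely many sinks, Topology 13 (1974), 9--18.

\bibitem{N79} S.~Newhouse, The abundance of wild hyperbolic sets and non-smooth stable sets for diffeomorphisms, Publ. Math. IH\'ES 50 (1979), 101--151.

\bibitem{R83} C.~Robinson, Bifurcation to infinitely many sinks, Comm. Math. Phys. 90 (1983), 433--459.

\bibitem{TY} L.~Tedeschini-Lalli, J.~A.~Yorke, How often do simple dynamical processes have infinitely many coexisting sinks?, Comm. Math. Phys. 106 (1986), 635--657.

\bibitem{GK} A.~Gorodetski, V.~Kaloshin, How often surface diffeomorphisms have infinitely many sinks and hyperbolicity of periodic points near a homoclinic tangency, Adv. Math. 208 (2007), 710--797.

\bibitem{BD} P.~Berger, J.~De Simoi, On the Hausdorff dimension of Newhouse phenomena, Ann. Henri Poincar\'e 17 (2016), 227--249.

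\bibitem{CCE} E.~Catsigeras, M.~Cerminara, H.~Enrich, Simultaneous continuation of infinitely many sinks near a quadratic homoclinic tangency, arXiv:0812.0610.

\bibitem{BMP} M.~Benedicks, M.~Martens, L.~Palmisano, Newhouse laminations, arXiv:1811.00617.

\bibitem{MPT} M.~Martens, L.~Palmisano, Z.~Tao, Newhouse laminations of polynomials on $\mathbb C^2$, arXiv:2001.07251.

\bibitem{P} L.~Palmisano, Laminations of coexisting attractors, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 25 (2024), 1611--1672.

\bibitem{B} P.~Berger, Generic family with robustly infinitely many sinks, Invent. Math. 205 (2016), 121--172.

\bibitem{Sh} L.~P.~Shilnikov, On a Poincar\'e--Birkhoff problem, Math. USSR Sb. 3 (1967).

\bibitem{PT} J.~Palis, F.~Takens, Hyperbolicity and Sensitive Chaotic Dynamics at Homoclinic Bifurcations, Cambridge University Press, 1993.

\bibitem{GaS} N.~K.~Gavrilov, L.~P.~Shilnikov, On three-dimensional dynamical systems close to systems with a structurally unstable homoclinic curve, I, II, Math. USSR Sb. 17 (1972), 467--485; 19 (1973), 139--156.

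\bibitem{GLT} S.~Gonchenko, D.~Li, D.~Turaev, Universal bifurcation patterns in the unfolding of a pair of homoclinic tangencies, arXiv:2212.03964.

\bibitem{DD} I.~Daubechies, R.~DeVore, Approximating a bandlimited function using very coarsely quantized data: a family of stable sigma-delta modulators of arbitrary order, Ann. of Math. 158 (2003), 679--710.

\bibitem{GST} S.~V.~Gonchenko, L.~P.~Shilnikov, D.~V.~Turaev, On dynamical properties of multidimensional diffeomorphisms from Newhouse regions, Nonlinearity 21 (2008), 923--972.

\end{thebibliography}
\end{document}
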